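\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}
\newtheorem{notation}[equation]{Notation}
\newtheorem{rem}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Th}{\mathsf T}
\newcommand{\Fh}{\mathsf F}
\newcommand{\Lie}[1]{\mathfrak{#1}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Id}{Id}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1. #2}}
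\newcommand{\case}[2]{\medskip\noindent\emph{Case #1. #2}}

\begin{document}

\title{Actions of Kazhdan groups on circle bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected Lie group with Kazhdan's property $(T)$, acting on a space $M$ with invariant probability measure $\mu$. For every Borel cocycle $\alpha\colon G\times M\to\Homeo(\T)$, we find an invariant measure on $M\times_\alpha\T$ that projects to $\mu$ and has no atoms on the fibers. The same holds with $\R$ in place of $\T$. If $\alpha$ takes values in $\Diff^1(\T)$, then it is cohomologous to a cocycle of isometries. This removes the assumptions of semisimplicity, higher rank and irreducibility from a theorem of Witte and Zimmer, and property $(T)$ is necessary. As a consequence, lattices in $\Sp(n,1)$ and $F_4^{-20}$ are not left-orderable, and all their actions on the circle have finite image. The topological statement does not extend to discrete groups: we construct a Kazhdan group of homeomorphisms of the circle that contains Thompson's group, and an infinite left-orderable Kazhdan group.
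\end{abstract}

\maketitle

\section{Introduction}

D.~Witte and R.~J.~Zimmer \cite{WZ} showed that a semisimple Lie group of higher real rank with Kazhdan's property $(T)$ can act on a circle bundle only by fiberwise isometries, in a measurable sense. Their theorem is a cocycle version of results of \'E.~Ghys \cite{Ghys} and of M.~Burger and N.~Monod \cite{BM} on lattices.

\begin{defn}
Let $G$ be a locally compact, second countable group.
\begin{itemize}
\item A \emph{probability $G$-space} is a standard Borel $G$-space $M$ with an invariant probability measure $\mu$.
\item A Borel map $\alpha\colon G\times M\to\Homeo(\Omega)$ is a \emph{cocycle} if $\alpha(gh,m)=\alpha(g,hm)\alpha(h,m)$. It defines the \emph{skew product} $M\times_\alpha\Omega$, on which $g(m,t)=(gm,\alpha(g,m)t)$.
\item $\lambda$ is Lebesgue measure, and $\Homeo^{\rm Leb}(\T)$ is the group of homeomorphisms of the circle $\T$ that preserve the class of $\lambda$.
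\end{itemize}
\end{defn}

\begin{thm}[{Witte--Zimmer \cite[Thm.~5.4]{WZ}}]\label{WZthm}
Let $G$ be a connected semisimple Lie group with property $(T)$ and real rank at least two, and let $M$ be an irreducible ergodic probability $G$-space. Then every cocycle $G\times M\to\Diff^1(\T)$ is cohomologous, in $\Homeo^{\rm Leb}(\T)$, to a cocycle into $\Isom(\T)$.
\end{thm}

The main step in their proof is to find an invariant measure on $M\times_\alpha\T$ when $\alpha$ is only $\Homeo(\T)$-valued \cite[Thm.~1.10]{WZ}. This step uses higher rank in an essential way.

\begin{rem}
Later work has followed two lines.
\begin{itemize}
\item A.~Navas \cite{Nav02,Nav06} treated all Kazhdan groups, but for diffeomorphisms of class $C^{1+\tau}$ with $\tau>1/2$ and, in the case of cocycles, under a condition on the size of the H\"older norms.
\item U.~Bader, A.~Furman and A.~Shaker \cite{BFS} extended the invariant measure theorem to other groups of higher rank. B.~Deroin and S.~Hurtado \cite{DH} proved that irreducible lattices in higher-rank semisimple groups with finite center have no nontrivial orientation-preserving action on $\R$. (See \cite{Mor} for the $p$-adic case.) They point to two remaining questions: the case of lattices in $\Sp(n,1)$ and $F_4^{-20}$, and the existence of a left-orderable Kazhdan group.
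\end{itemize}
For smooth measure-preserving actions of Kazhdan groups in higher dimensions, see the recent work of H.~Lee and N.~Miller \cite{LM}.
\end{rem}

We show that, for connected Lie groups, property $(T)$ is the only assumption needed, and that it gives a stronger conclusion.

\begin{thm}\label{main}
Let
\begin{itemize}
\item $G$ be a connected Lie group with property $(T)$;
\item $(M,\mu)$ be a probability $G$-space;
\item $\Omega$ be either $\T$ or $\R$; and
\item $\alpha\colon G\times M\to\Homeo(\Omega)$ be a cocycle.
\end{itemize}
Then $M\times_\alpha\Omega$ has a $G$-invariant probability measure $\int_M\nu_m\,d\mu(m)$ that projects to $\mu$, such that almost every fiber measure $\nu_m$ is atomless.
\end{thm}

For $\Omega=\T$, the maps $t\mapsto\nu_m([0,t])$ are therefore continuous, and they semiconjugate $\alpha$ to a cocycle into $\Isom(\T)$. As far as we know, this conclusion, and the statement for $\Omega=\R$, are new even for $G=\operatorname{SL}(3,\R)$. The following example shows that the semiconjugacy cannot be improved to a conjugacy.

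\begin{eg}
Assume $G$ is not compact. Let $M$ be the Poisson point process on $G\times\T$ whose intensity is the product of Haar measures, with $G$ acting on the first coordinate. For $m\in M$, enumerate the points $(x,t)\in m$ in a Borel way, and blow up the second coordinate of the $n$th point to an interval of length $2^{-n}$. The result is a circle. Let $\alpha(g,m)$ be the homeomorphism that takes the interval of $(x,t)$ affinely onto the interval of $(gx,t)$. Given an invariant measure as in Theorem~\ref{main}, assign to $B\subset G$ the expected mass of the intervals with $x\in B$. This is a finite invariant measure on $G$, so it is $0$. Hence $\nu_m$ does not have full support.
\end{eg}

For differentiable cocycles we do get a conjugacy, and there is a converse.

\begin{thm}\label{C1}
For a connected Lie group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ has property $(T)$.
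\item For every probability $G$-space $M$, every cocycle $G\times M\to\Diff^1(\T)$ is cohomologous, in $\Homeo^{\rm Leb}(\T)$, to a cocycle into $\Isom(\T)$.
\item The conclusion of Theorem~\ref{main} holds for all $M$ and $\alpha$ when $\Omega=\T$.
\item The conclusion of Theorem~\ref{main} holds for all $M$ and $\alpha$ when $\Omega=\R$.
\end{enumerate}
\end{thm}

Taking $M=G/\Gamma$ settles the first of the two questions above.

\begin{cor}\label{lattice}
Let $\Gamma$ be a lattice in a connected Lie group with property $(T)$, such as $\Sp(n,1)$ with $n\ge2$, or $F_4^{-20}$. Then every homomorphism $\Gamma\to\Homeo(\T)$ has finite image, and every homomorphism $\Gamma\to\Homeo_+(\R)$ is trivial. In particular, $\Gamma$ is not left-orderable, unless it is trivial.
\end{cor}

It is natural to expect Theorem~\ref{main} to hold for every locally compact Kazhdan group. This is false, even when $M$ is a point, and the counterexample settles the second question.

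\begin{thm}\label{counter}
There is a finitely generated subgroup $\Gamma$ of $\Homeo_+(\T)$, such that:
\begin{enumerate}
\item $\Gamma$ has property $(T)$;
\item $\Gamma$ contains Thompson's group $\Th$, so it preserves no probability measure on $\T$; and
\item the group of all lifts of elements of $\Gamma$ to $\R$ is an infinite left-orderable group with property $(T)$.
\end{enumerate}
Furthermore, $\Gamma$ can be chosen to contain a copy of any given finitely generated left-orderable group.
\end{thm}

\begin{rem}
B.~Duchesne \cite{Duc} had found a Kazhdan group acting on the circle that is Polish but not locally compact. R.~Sauer and E.~Schesler \cite{SS} recently proved, by a different method, that the Brin--Thompson groups $nV$ have property $(T)$ for large $n$.

The group $\Gamma$, like every countable subgroup of $\Homeo(\T)$, is conjugate to a group of bi-Lipschitz maps \cite[Thm.~D]{DKN}. We do \emph{not} know whether the implication (1)$\Rightarrow$(2) of Theorem~\ref{C1} holds for discrete groups. Also, Corollary~\ref{lattice} says nothing about the higher-rank lattices without property $(T)$ that are covered by \cite{DH}.
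\end{rem}

The proof of Theorem~\ref{main} is a Bochner argument in the tradition of Matsushima \cite{Mat}, Corlette \cite{Cor} and Mok--Siu--Yeung \cite{MSY}. We apply it to the distribution function $f$ of an almost harmonic family of measures on the fibers. (Harmonic measures have been used in dimension one by Thurston, see \cite{AMN}, and in \cite{DKNP,DH}.) The difficulty is that we must integrate against $df$, which is not invariant. The new point is that the resulting error terms cancel, because the fibers are one-dimensional.

Section~\ref{prelim} fixes notation and collects the results we quote. Section~\ref{crucial} proves the Bochner inequality, and Section~\ref{mainpf} deduces Theorem~\ref{main}. Section~\ref{other} proves Theorem~\ref{C1} and Corollary~\ref{lattice}. Section~\ref{discrete}, which is independent of Sections~\ref{crucial}--\ref{other}, proves Theorem~\ref{counter}.

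\section{Preliminaries}\label{prelim}

\subsection{Probability measures}

From now on we identify $\R$ with the interior of $I=[0,1]$, and $\Omega$ denotes $\T$ or $I$. Cocycles, invariant sets and equivariant maps that are defined almost everywhere will be corrected on null sets without comment \cite[App.~B]{Zim}.

\begin{notation}
Let $\alpha\colon G\times M\to\Homeo_+(\Omega)$ be a cocycle.
\begin{itemize}
\item A \emph{field} is a Borel family $\omega=(\omega_m)_{m\in M}$ of finite signed measures on $\Omega$. The group acts by $(g\omega)_m=\alpha(g,g^{-1}m)_*\omega_{g^{-1}m}$. We write $\int\omega=\int_M\omega_m(\Omega)\,d\mu$.
\item $\mathcal P$ is the set of fields of probability measures, modulo null sets. It is compact and metrizable in the weak* topology of $L^1(M;C(\Omega))^*$, and each $g\in G$ acts on it by a homeomorphism. Its fixed points are the invariant measures on $M\times_\alpha\Omega$ that project to $\mu$.
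\item $\mathcal P_0\subset\mathcal P$ is the set of atomless fields. As in \cite[Thm.~4.4]{WZ}, we compare fields by their values on intervals $J$:
\[ D(\nu,\nu')=\int_M\sup_J|\nu_m(J)-\nu'_m(J)|\,d\mu . \]
This is a $G$-invariant metric. If $D(\nu_n,\nu_n')\to0$, then $\nu_n-\nu_n'\to0$ in the weak* topology.
\end{itemize}
\end{notation}

\begin{lem}[Mautner phenomenon]\label{mautner}
The stabilizer of $\nu\in\mathcal P_0$ is closed. If it contains a sequence $a_n$, and $a_nua_n^{-1}\to e$, then it contains $u$.
\end{lem}

\begin{proof}
By passing to distribution functions, we see that $(\mathcal P_0,D)$ is separable. So, for each $\epsilon>0$, there is a set $B\subset G$ of positive Haar measure, such that $B\nu$ has diameter less than $\epsilon$. Then $B^{-1}B$ is a neighborhood of $e$ that moves $\nu$ by less than $\epsilon$. Thus $g\mapsto g\nu$ is continuous, and $D(u\nu,\nu)=D(a_nua_n^{-1}\nu,\nu)\to0$.
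\end{proof}

\begin{defn}
A \emph{section} is a measurable map $M\to(0,1)$. We say $G$ has \emph{property $(L)$} if every cocycle into $\Homeo_+(I)$, over every probability $G$-space, has an equivariant section.
\end{defn}

\begin{lem}\label{L}
Assume $G$ has property $(L)$.
\begin{enumerate}
\item Every cocycle into $\Homeo_+(I)$ has an invariant field in $\mathcal P_0$.
\item If a cocycle into $\Homeo_+(\T)$ has an invariant field in $\mathcal P$, then it has one in $\mathcal P_0$.
\item If $G'$ has property $(L)$, then so does $G'\times G$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $s<s'$ are equivariant maps $M\to I$, then the intervals $[s(m),s'(m)]$ carry a cocycle, so there is an equivariant section strictly between $s$ and $s'$. Starting from $s_0=0$ and $s_1=1$, we obtain equivariant maps $s_r$, strictly increasing in the dyadic rational $r\in I$. The function $F_m(t)=\sup\{r\mid s_r(m)\le t\}$ is nondecreasing with dense range in $I$, so it is continuous. The field $(dF_m)$ is invariant.

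(2) Let $\nu$ be invariant. Following \cite[pf.\ of Thm.~5.4]{WZ}, we pull the cocycle back to the probability $G$-space $(M\times_\alpha\T,\nu)$. Cutting the circle over $(m,s)$ at the point $s$ gives a cocycle into $\Homeo_+(I)$, so (1) provides an invariant atomless field $\nu'_{(m,s)}$. Then $\int\nu'_{(m,s)}\,d\nu_m(s)$ is invariant and atomless.

(3) The essential supremum of all $G$-equivariant sections is $1$. Otherwise, we could apply $(L)$ to the interval above it, over the invariant set where it is less than $1$. So there are $G$-equivariant sections increasing to $1$, and likewise decreasing to $0$.

Let $s$ be a $G'$-equivariant section, and let $\mathcal I$ be the $\sigma$-algebra of $G$-invariant sets. Let $\mathcal T$ be the set of $G$-equivariant sections $t$ with $\mu(s\le t\mid\mathcal I)\ge1/2$ a.e. By patching the above sections along sets in $\mathcal I$, we see that $\mathcal T\ne\emptyset$, and that there is a $G$-equivariant section $t_-$ with $\mu(s\le t_-\mid\mathcal I)<1/2$ a.e. For $t\in\mathcal T$, the set $\{t\le t_-\}$ lies in $\mathcal I$, so it must be null. Hence the essential infimum of $\mathcal T$ is a section. It is equivariant for $G$, and also for $G'$, because $G'$ permutes $\mathcal T$.
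\end{proof}

\begin{rem}\label{orient}
A cocycle into $\Homeo(\Omega)$ defines an orientation double cover $M\times\{\pm1\}$. Over this cover, a reflection conjugates the cocycle into $\Homeo_+(\Omega)$ (cf.\ \cite[Lem.~4.2]{WZ}). Averaging an invariant field over the two sheets gives an invariant field over $M$. The average is atomless, or equivalent to $\lambda$, if the original field is. So we only need to consider orientation-preserving cocycles.
\end{rem}

We use two results of Witte and Zimmer. In both, $M$ is any probability $G$-space.

\begin{thm}[{\cite[Cors.~6.2 and 5.3]{WZ}}]\label{WZtools}
\leavevmode
\begin{enumerate}
\item If $G$ is a connected semisimple Lie group with no factor of real rank one, then every cocycle into $\Homeo(\T)$ has an invariant field in $\mathcal P$.
\item If $G$ has property $(T)$, and a cocycle into $\Diff^1_+(\T)$ has an equivariant map $M\to\T$, then it has an invariant field of probability measures equivalent to $\lambda$.
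\end{enumerate}
\end{thm}

\subsection{Lie theory}

\begin{notation}\label{Hnot}
In Sections~\ref{crucial} and~\ref{mainpf}:
\begin{itemize}
\item $H$ is a simply connected Lie group whose Lie algebra $\Lie h$ is $\Lie{sl}(3,\R)$, $\Lie{sp}(4,\R)\cong\Lie{so}(2,3)$, or $\Lie{sp}(2,1)$.
\item $\Lie h=\Lie k\oplus\Lie p$ is a Cartan decomposition, $\Lie z$ is the center of $\Lie k$, and $\Lie k'=[\Lie k,\Lie k]$. The connected subgroups for $\Lie k$ and $\Lie k'$ are $K$ and $K'$. The group $K'$ is compact, and $K=K'$ unless $\Lie h=\Lie{sp}(4,\R)$.
\item $\langle\,,\rangle$ is the Killing form, $(X_a)$ is an orthonormal basis of $\Lie p$, and $(Z_i)$ is an orthonormal basis of $\Lie k$ for $-\langle\,,\rangle$ that is adapted to $\Lie z\oplus\Lie k'$.
\item For $Z\in\Lie k$, $\hat Z$ is the skew matrix $\hat Z_{ab}=\langle[Z,X_a],X_b\rangle$. Thus $[X_a,X_b]=-\sum_i(\hat Z_i)_{ab}Z_i$.
\item $\Delta=\sum X_a^2$, and $\mathcal C=\Delta-\sum Z_i^2$ is the Casimir element. We regard both as distributions supported at $e$.
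\end{itemize}
\end{notation}

Since $\Ad K$ is compact, there is a real $\psi\in C_c^\infty(H)$ with $\int\psi^2=1$ that is invariant under left translation by $K'$ and under conjugation by $K$. Put $\varphi=\psi^2$. Under convolution, $\varphi$ commutes with $\mathcal C$ and with each $Z_i$, hence with $\Delta$.

By Hunt's theorem \cite{Hunt}, $\Delta$ generates a convolution semigroup $(p_t)$ of probability measures on $H$. For $\epsilon>0$, the probability measure $\rho_\epsilon=\epsilon\int_0^\infty e^{-\epsilon t}p_t\,dt$ satisfies $\Delta*\rho_\epsilon=\epsilon(\rho_\epsilon-\delta_e)$. Therefore
\begin{equation}\label{resolvent}
\Delta*\varphi*\rho_\epsilon=\epsilon(\varphi*\rho_\epsilon-\varphi).
\end{equation}

\subsection{Kazhdan's property $(T)$}

A noncompact simple Lie group has property $(T)$ exactly when it has real rank at least two, or is locally isomorphic to $\Sp(n,1)$ with $n\ge2$ or to $F_4^{-20}$ \cite{BHV}. In the first case its Lie algebra contains $\Lie{sl}(3,\R)$ or $\Lie{sp}(4,\R)$ \cite[Prop.~I.1.6.2]{Mar}. In the other cases it contains $\Lie{sp}(2,1)$.

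By an \emph{affine action} we mean a continuous action by affine isometries on a real Hilbert space. In an affine action, a subgroup has a fixed point if and only if it has bounded orbits.

\begin{thm}\label{Tfacts}
\leavevmode
\begin{enumerate}
\item \textup{(Delorme--Guichardet \cite[Thm.~2.12.4]{BHV})} $G$ has property $(T)$ if and only if every affine action of $G$ has a fixed point.
\item \textup{(Mok, Korevaar--Schoen; see \cite[Thm.~6.1]{Sha00}, \cite[\S5]{Mim})} If a group with finite generating set $S$ does not have property $(T)$, then it has an affine action with $\max_{s\in S}\|sx-x\|\ge1$ for all $x$.
\item \textup{(Shalom \cite[\S3]{Sha99}, Cornulier--Tessera \cite[Cor.~2]{CT})} Let $\mathcal A=\Z[t]^3$, and let $\Phi$ be a free group of finite rank that acts on $\mathcal A$ through a surjection onto $\EL_3(\Z[t])$. Then $\mathcal A$ has a fixed point in every affine action of $\Phi\ltimes\mathcal A$.
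\item \textup{(Serre \cite[Thm.~1.7.11]{BHV})} If a countable group has finite abelianization, and is a central extension of a group with property $(T)$, then it has property $(T)$.
\end{enumerate}
\end{thm}

In (3), Shalom proves relative property $(T)$ for the pair $(\EL_2(\Z[t])\ltimes\Z[t]^2,\Z[t]^2)$. The version for $\EL_3$ follows, because $\mathcal A$ is the sum of two coordinate planes. Cornulier and Tessera show that one may replace the acting group by any countable group that surjects onto it.

\section{A crucial lemma}\label{crucial}

Matrices are indexed by the basis $(X_a)$, and $\langle U,V\rangle=\sum U_{ab}V_{ab}$. A \emph{curvature tensor} is an array with
\[ Q_{abcd}=-Q_{bacd}=Q_{cdab},\qquad Q_{abcd}+Q_{bcad}+Q_{cabd}=0 . \]
It defines a symmetric bilinear form on all matrices, and a symmetric operator on skew matrices:
\[ B(U,V)=\sum Q_{abcd}U_{ac}V_{bd},\qquad (QW)_{ab}=\tfrac12\sum Q_{abcd}W_{cd}. \]
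Since $B(U^T,V^T)=B(U,V)$, symmetric matrices are $B$-orthogonal to skew ones. For skew $W$ and $W'$, the cyclic identity gives $B(W,W')=\langle QW,W'\rangle$.

Tensors of the following kind are the basis of \cite{MSY}. We need a few specific properties, so we give explicit formulas.

\begin{lem}\label{tensor}
There is a $K$-invariant curvature tensor $Q$ on $\Lie p$, such that:
\begin{enumerate}
\item $B(S,S)\le12(\tr S)^2$ for every symmetric $S$;
\item $Q\hat Z=0$ for $Z\in\Lie z$, and $\sum_i\langle Q\hat Z_i,\hat Z_i\rangle<0$; and
\item if $\Lie h=\Lie{sp}(2,1)$, so that $\Lie k=\Lie{sp}(2)\oplus\Lie{sp}(1)$, then $Q$ preserves the orthogonal complement of $\widehat{\Lie{sp}(1)}$ and is nonnegative on it.
\end{enumerate}
\end{lem}

\begin{proof}
A symmetric matrix $P$ and a skew matrix $J$ give curvature tensors
\[ Q^P_{abcd}=P_{ac}P_{bd}-P_{ad}P_{bc},\qquad Q^J_{abcd}=J_{ac}J_{bd}-J_{ad}J_{bc}+2J_{ab}J_{cd}. \]
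For symmetric $S$ and skew $W$, we have
\begin{align*}
B^P(S,S)&=\langle P,S\rangle^2-\langle S,PSP\rangle, & Q^PW&=PWP,\\
B^J(S,S)&=3\langle S,JSJ^T\rangle, & Q^JW&=JWJ^T+\langle J,W\rangle J .
\end{align*}

\case{1}{$\Lie h=\Lie{sl}(3,\R)$.}
Here $\Lie p$ is the $5$-dimensional irreducible representation of $\Lie k=\Lie{so}(3)$. Its standard generators $J_1,J_2,J_3$ satisfy $\sum J_i^2=-6$ and $\langle J_i,J_j\rangle=10\delta_{ij}$. Put $\Theta U=\sum J_iUJ_i^T$. The Casimir operator of $\Lie{so}(3)$ on matrices is $12-2\Theta$. So $\Theta=6-j(j+1)/2$ on the component of spin $j$, where $0\le j\le4$. In particular, $\Theta\ge-4$. Let $Q=12Q^{\Id}-\sum Q^{J_i}$. Then
\[ B(S,S)=12(\tr S)^2-3\langle S,(4+\Theta)S\rangle,\qquad QJ_i=(12-5-10)J_i=-3J_i . \]

\case{2}{$\Lie h=\Lie{so}(2,3)$.}
Here $\Lie p=\R^2\otimes\R^3$. Let $j=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, $p_1=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and $p_2=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Put $J=j\otimes1$ and $P_i=p_i\otimes1$. Then $\hat{\Lie z}=\R J$ and $\hat{\Lie k}'=1\otimes\Lie{so}(3)$. Let $Q=3Q^{\Id}-2Q^{P_1}-2Q^{P_2}-Q^J$. Then
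\[ B(S,S)=3(\tr S)^2-2\sum\langle P_i,S\rangle^2-\langle S,\Theta S\rangle, \]
where $\Theta U=3U-2\sum P_iUP_i+3JUJ^T$. On matrices $u\otimes v$, the operator $\Theta$ is the scalar $2$, $10$ or $0$, according as $u$ is $1$, $j$ or $p_i$. So $\Theta\ge0$. Also $QJ=(3+4-1-6)J=0$, and $Q=3-4-1=-2$ on $\hat{\Lie k}'$.

\case{3}{$\Lie h=\Lie{sp}(2,1)$.}
Here $\Lie p=\mathbb H^2$, and $\widehat{\Lie{sp}(1)}$ is spanned by the three complex structures $J_1,J_2,J_3$. Put $\Theta U=\sum J_iUJ_i^T$. Then $(1+\Theta)/4$ is the orthogonal projection onto the quaternion-linear matrices. Let $Q=3Q^{\Id}-\sum Q^{J_i}$. Then
\[ B(S,S)=3(\tr S)^2-3\langle S,(1+\Theta)S\rangle,\qquad QW=(3-\Theta)W-\sum\langle J_i,W\rangle J_i . \]
So $Q$ is $-4$ on $\widehat{\Lie{sp}(1)}$, it is $0$ on $\widehat{\Lie{sp}(2)}$, and it is $4$ on the complement of $\hat{\Lie k}$.
\end{proof}

Fix this $Q$, and put
\[ Y_{cd}=\sum_{a,b}Q_{abcd}X_aX_b=-\sum_i(Q\hat Z_i)_{cd}Z_i . \]
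By \ref{tensor}(2), we have $Y_{cd}\in\Lie k'$. The quadratic form $x\mapsto\sum x_c\langle[Y_{cd},X_d],x\rangle$ on $\Lie p$ is $K$-invariant, and its trace is $\sum\langle Q\hat Z_i,\hat Z_i\rangle<0$. Since $\Lie p$ is irreducible, this form is $-\kappa|x|^2$ for some $\kappa>0$.

Now let $X\mapsto u_X$ be a $K'$-equivariant linear map from $\Lie p$ to the smooth vectors of a representation of $H$, and write $u_a=u_{X_a}$. Then $Y_{cd}u_d=u_{[Y_{cd},X_d]}$. So, for any symmetric bilinear pairing $(\,,)$,
\begin{equation}\label{curv}
\sum Q_{abcd}\,(u_c,X_aX_bu_d)=-\kappa\sum(u_c,u_c).
\end{equation}

The next lemma is needed only for the circle. Let $V$ be an orthogonal representation of $H$. A \emph{$k$-form} is an element of $\Hom_K(\Lambda^k\Lie p,V^\infty)$. Let $\partial$ be the differential of relative Lie algebra cohomology, and $\partial^*$ its adjoint. We extend $B$ to $V$-valued matrices by using the inner product of $V$.

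\begin{lem}\label{closed}
If $\Lie h=\Lie{sp}(2,1)$, and $W$ is a $2$-form with $\partial W=0$, then $B(W,W)\ge0$.
\end{lem}

\begin{proof}
The operator $\mathcal C$ is essentially self-adjoint on $V^\infty$ \cite{NS} and commutes with $H$. By decomposing $V$ into spectral subspaces, we may assume that $\mathcal C$ is either $0$, or bounded and invertible. Kuga's Lemma \cite[\S II.2]{BW} states that $\partial\partial^*+\partial^*\partial=-\mathcal C$.

\case{1}{$\mathcal C$ is invertible.}
Then $W=\partial u$, where $u=-\partial^*\mathcal C^{-1}W$. Write the matrix $(X_au_b)$ as $S+W/2$, with $S$ symmetric. We have $\tr S=-\partial^*u=0$. Since $X_a$ is skew-adjoint, \eqref{curv} gives $B(S,S)+B(W,W)/4=\kappa\sum\|u_c\|^2$. By \ref{tensor}(1), $B(S,S)\le0$, so $B(W,W)\ge0$.

\case{2}{$\mathcal C=0$.}
Then every form is closed. This applies to the component $W'=\sum J_i\otimes w_i$ of $W$ in $\widehat{\Lie{sp}(1)}$. Given $X\in\Lie p$, choose $Y\ne0$ orthogonal to the quaternionic line through $X$. Then
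\[ 0=\partial W'(X,Y,J_iY)=\pm|Y|^2Xw_i . \]
So each $w_i$ is $H$-invariant. Since $W'$ is $K$-equivariant, and $\Lie{sp}(1)$ has no nonzero $K$-fixed vector, we conclude that $W'=0$. Now \ref{tensor}(3) applies.
\end{proof}

\begin{notation}\label{calculus}
Fix a cocycle $H\times M\to\Homeo_+(\Omega)$.
\begin{itemize}
\item $\mathcal M$ is the Banach space of atomless fields with $\sup_m|\omega_m|(\Omega)<\infty$.
\item $\mathcal B$ is the Banach algebra of bounded Borel functions on $M\times_\alpha\Omega$ that are continuous and of uniformly bounded variation on the fibers. Its norm is the supremum over $m$ of the sum of the maximum modulus and the variation.
\end{itemize}
We do not factor out null sets here. The group $H$ acts on both spaces by isometries, and an element is \emph{smooth} if its orbit map is $C^\infty$ in norm. The fiberwise Stieltjes differential $d\colon\mathcal B\to\mathcal M$, the products, and the functional $\int$ are bounded and equivariant. Hence, on smooth elements, each $X\in\Lie h$ commutes with $d$, obeys the Leibniz rule, and satisfies
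\begin{equation}\label{stokes}
\int X\omega=0 .
\end{equation}
By continuity on the fibers, we also have $d(uv)=u\,dv+v\,du$. So we may integrate by parts on each fiber, provided that $uv$ vanishes at the endpoints when $\Omega=I$.

Let $\nu\in\mathcal M$ be a smooth, $K'$-invariant field of probability measures. For $X\in\Lie p$, we define $f_X\in\mathcal B$ with $df_X=X\nu$ as follows.
\begin{itemize}
\item If $\Omega=I$, let $f(m,t)=\nu_m([0,t])$ and $f_X=Xf$. Then $f_X$ and its derivatives along $H$ vanish at both endpoints.
\item If $\Omega=\T$, let $f_X(m,t)=\int(X\nu)_m([s,t])\,d\nu_m(s)$. This is the primitive of $(X\nu)_m$ whose $\nu_m$-mean is zero. (The normalization is that of Thurston's connection; see \cite{AMN}.)
\end{itemize}
In both cases, $X\mapsto f_X$ is a $K'$-equivariant linear map into the smooth vectors. We write $f_a=f_{X_a}$, $|\nabla f|^2=\sum f_a^2$, and $\Delta f=\sum X_af_a$.
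\end{notation}

\begin{prop}[Bochner inequality]\label{bochner}
Assume that $\Omega=I$, or that $\Lie h=\Lie{sp}(2,1)$. Then
\[ \kappa\int|\nabla f|^2\,\nu\le12\int(\Delta f)^2\,\nu . \]
Furthermore, $\Delta f$ has a zero on each fiber.
\end{prop}

\begin{proof}
Put $U_{ab}=X_af_b$ and $\theta_{ab}=f_a\,df_b$. Let $U=S+W$ and $\theta=\theta^++\theta^-$ be their decompositions into symmetric and skew parts. Note that $\tr S=\Delta f$.

\step{1}{We have}
\begin{equation}\label{identity}
\kappa\int|\nabla f|^2\nu=\int B(S,S)\nu+\int B(W,W)\nu-2\int B(W,\theta^-).
\end{equation}
Apply \eqref{stokes} to
\[ X_a(f_cU_{bd}\,\nu)=U_{ac}U_{bd}\,\nu+f_c(X_aX_bf_d)\,\nu+U_{bd}\,\theta_{ca}, \]
and contract with $Q_{abcd}$. By \eqref{curv}, this gives
\begin{equation}\label{first}
\kappa\int|\nabla f|^2\nu=\int\bigl(B(S,S)+B(W,W)\bigr)\nu+\int B(S,\theta^+)-\int B(W,\theta^-).
\end{equation}
Next apply \eqref{stokes} to
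\[ X_b(f_af_c\,df_d)=U_{ba}\theta_{cd}+U_{bc}\theta_{ad}+f_af_c\,dU_{bd}. \]
Integration by parts on the fibers replaces the last term with $-U_{bd}(\theta_{ac}+\theta_{ca})$. When we contract with $Q_{abcd}$, the three terms become
\[ -2B(W,\theta^-),\qquad -B(S,\theta^+)-B(W,\theta^-),\qquad -2B(S,\theta^+). \]
Hence $\int B(S,\theta^+)=-\int B(W,\theta^-)$. Substituting this into \eqref{first} yields \eqref{identity}.

\medskip
By \ref{tensor}(1), it remains to show that the last two terms of \eqref{identity} have nonpositive sum.

\step{2}{The case $\Omega=I$.}
We have $W_{ab}=\frac12[X_a,X_b]f$, so $W=-\frac12\sum(Z_if)\hat Z_i$. Since $f$ is $K'$-invariant, $W$ takes its values in $\hat{\Lie z}$. By \ref{tensor}(2), $QW=0$, so both terms vanish. The function $\Delta f$ is $0$ at the endpoints.

\step{3}{The case $\Omega=\T$ and $\Lie h=\Lie{sp}(2,1)$.}
Since $\nu$ is $K$-invariant, $dW_{ab}=\frac12[X_a,X_b]\nu=0$. So $W$ is a function of $m$ alone. Differentiating the relation $\int_\T f_b\,d\nu_m=0$ along $X_a$, we find on each fiber that
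\[ \int_\T U_{ab}\,d\nu_m=-\int_\T f_b\,df_a=\int_\T\theta_{ab}. \]
The right side is skew in $a,b$. Therefore $S$ has mean zero on each fiber, so $\Delta f$ has a zero there, and the fiber integral of $\theta^-$ is $W$. Thus the last two terms of \eqref{identity} add up to $-\int_MB(W,W)\,d\mu$.

Now $W$ is a $2$-form with values in $L^2(M)$. It is closed, because the cyclic sums over $a,b,c$ satisfy
\[ 2\sum X_cW_{ab}=\sum[X_c,X_a]f_b=\sum f_{[[X_c,X_a],X_b]}=0 \]
by the Jacobi identity. So Lemma~\ref{closed} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{mainpf}

We first treat the three groups $H$ of Notation~\ref{Hnot}. Given a field $\sigma\in\mathcal M$ of probability measures, put
\[ \nu^0=\varphi*\sigma,\qquad\nu^\epsilon=\varphi*\rho_\epsilon*\sigma\quad(\epsilon>0), \]
where $\rho*\sigma=\int g\sigma\,d\rho(g)$. These are $K'$-invariant atomless fields of probability measures. They are smooth, because $\varphi$ is a smooth vector of $L^1(H)$. By \eqref{resolvent},
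\begin{equation}\label{almostharm}
\Delta\nu^\epsilon=\epsilon(\nu^\epsilon-\nu^0).
\end{equation}

\begin{lem}\label{limit}
Assume that $\Omega=I$, or that $\Lie h=\Lie{sp}(2,1)$. Then every weak* limit point of $\nu^\epsilon$, as $\epsilon\to0$, is $H$-invariant.
\end{lem}

\begin{proof}
Use Notation~\ref{calculus} with $\nu=\nu^\epsilon$. By \eqref{almostharm}, the oscillation of $\Delta f$ on each fiber is at most $\epsilon$. Since $\Delta f$ has a zero there, $|\Delta f|\le\epsilon$. So Proposition~\ref{bochner} gives $\int|\nabla f|^2\nu\le12\epsilon^2/\kappa$.

We have $df_a=(2\psi\,X_a\psi)*\rho_\epsilon*\sigma$, and $f_a$ has a zero on each fiber. So the Cauchy--Schwarz inequality gives, on the fiber over $m$,
\[ \max f_a^2\le2\int_\Omega|f_a|\,|df_a|\le4\|X_a\psi\|_2\Bigl(\int_\Omega f_a^2\,d\nu_m\Bigr)^{1/2}. \]
Hence $\int_M\max|f_a|\,d\mu\to0$. Since $\exp(tX_a)\nu-\nu=\int_0^t\exp(sX_a)\,df_a\,ds$, it follows that
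\[ D\bigl(\exp(tX_a)\nu^\epsilon,\nu^\epsilon\bigr)\le2|t|\int_M\max|f_a|\,d\mu\to0 . \]
The elements $\exp(tX_a)$ generate $H$, so every limit point is $H$-invariant.
\end{proof}

\begin{cor}\label{circle}
Let $H=\Sp(2,1)$, and let $G'$ be any locally compact, second countable group. If a cocycle of $G'\times H$ into $\Homeo_+(\T)$ has a $G'$-invariant field in $\mathcal P_0$, then it has a $(G'\times H)$-invariant field in $\mathcal P$.
\end{cor}

\begin{proof}
Take $\sigma$ to be $G'$-invariant. Then each $\nu^\epsilon$ is $G'$-invariant, and so is each limit point.
\end{proof}

On the interval, we must also keep the measures from escaping to the endpoints.

\begin{prop}\label{line}
Each of the three groups $H$ has property $(L)$.
\end{prop}

\begin{proof}
Let $\Omega=I$ and $\sigma_m=\lambda$. Choose a sequence $\epsilon\to0$ along which $\nu^\epsilon$ converges to a field $\nu^*$. This field is invariant, by Lemma~\ref{limit}. If $\nu^*_m\bigl((0,1)\bigr)>0$ for a.e.\ $m$, then the smallest median of the restriction of $\nu_m^*$ to $(0,1)$ is an equivariant section.

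Suppose not. The construction of $\nu^\epsilon$ is compatible with restriction to invariant subsets of $M$, so we may assume that almost every $\nu^*_m$ is carried by $\{0,1\}$. Then
\begin{equation}\label{escape}
\int u\,\nu^\epsilon\to0\quad\text{for every $u\in\mathcal B$ that vanishes at the endpoints.}
\end{equation}
Let $f$ and $f^0$ be the distribution functions of $\nu=\nu^\epsilon$ and $\nu^0$. Put $w=f-f^0$, so that $\Delta f=\epsilon w$. Write $\|\cdot\|$ for the norm of $L^2(\nu)$.

\step{1}{We have $\|w\|\to0$.}
Applying \eqref{stokes} to $\sum X_a(wf_a\nu)$ gives
\[ 0=\int\sum(f_a-f^0_a)f_a\,\nu+\epsilon\|w\|^2+\tfrac12\int w\,d|\nabla f|^2 . \]
By integration by parts, the last term is $-\frac12\int|\nabla f|^2(\nu-\nu^0)$. Hence
\[ \epsilon\|w\|^2=\int\sum f_af_a^0\,\nu-\tfrac12\int|\nabla f|^2(\nu+\nu^0)\le\|\nabla f\|\,\|\nabla f^0\| . \]
Proposition~\ref{bochner} says that $\|\nabla f\|\le\sqrt{12/\kappa}\;\epsilon\|w\|$. Therefore $\|w\|\le\sqrt{12/\kappa}\,\|\nabla f^0\|$. This tends to $0$ by \eqref{escape}, because $|\nabla f^0|^2$ does not depend on $\epsilon$.

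\step{2}{A contradiction.}
Since $\nu=df$ is atomless, $\int f(1-f)\,\nu=1/6$. On the other hand, $\int f^0(1-f^0)\,\nu\to0$ by \eqref{escape}. The two integrands differ by at most $|w|$, which contradicts Step~1.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Remark~\ref{orient}, we may assume that $\alpha$ preserves orientation. Let $\Lie s_1,\dots,\Lie s_r$ be the noncompact simple factors of a Levi subalgebra of $\Lie g$. The adjoint group of $\Lie s_i$ is a quotient of $G$, so it has property $(T)$. Hence $\Lie s_i$ contains a subalgebra $\Lie h_i$ as in Notation~\ref{Hnot}. The inclusions give a homomorphism $H_1\times\dots\times H_r\to G$, and we pull back the action and the cocycle along it.

\step{1}{Some $\nu\in\mathcal P_0$ is invariant under $H_1\times\dots\times H_r$.}
By Proposition~\ref{line} and Lemma~\ref{L}(3), every product of some of the groups $H_i$ has property $(L)$. If $\Omega=I$, apply Lemma~\ref{L}(1).

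Suppose $\Omega=\T$, and number the factors so that $H_1,\dots,H_k$ are the ones of real rank two. By Theorem~\ref{WZtools}(1) and Lemma~\ref{L}(2), their product has an invariant field in $\mathcal P_0$. We now adjoin the copies of $\Sp(2,1)$ one at a time, each time applying Corollary~\ref{circle} and then Lemma~\ref{L}(2).

\step{2}{$\nu$ is invariant under a closed, cocompact, normal subgroup of $G$.}
Choose a nonzero element of $\Lie p_i\subset\Lie h_i$ for each $i$, and let $X$ be their sum. Then $\ad X$ is diagonalizable over $\R$ on $\Lie g$. Let $\Lie n$ be the subalgebra generated by the eigenspaces with nonzero eigenvalue. It is normalized by the kernel of $\ad X$, so it is an ideal. It meets each $\Lie s_i$ nontrivially, so it contains each $\Lie s_i$.

Let $N$ be the closure of the corresponding connected subgroup. By Lemma~\ref{mautner}, applied to the elements $\exp(\pm nX)$, the group $N$ fixes $\nu$. The connected Lie group $G/N$ has compact Levi factor, so it is amenable. It also has property $(T)$, so it is compact.

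\medskip
The average of $g\nu$ over $G/N$ is now a $G$-invariant atomless field. When $\Omega=I$, it gives no mass to the endpoints, so it is carried by $\R$.
\end{proof}

\section{Differentiable cocycles and lattices}\label{other}

\begin{proof}[Proof of Theorem~\ref{C1}]
Theorem~\ref{main} shows that (1) implies (3) and (4).

(1)$\Rightarrow$(2). We argue as in \cite[pf.\ of Thm.~5.4]{WZ}. Assume first that $\alpha$ preserves orientation, and let $\nu$ be given by Theorem~\ref{main}. The pullback of $\alpha$ to $(M\times_\alpha\T,\nu)$ has the equivariant map $(m,s)\mapsto s$. So Theorem~\ref{WZtools}(2) provides an invariant field $\nu'_{(m,s)}$ of measures equivalent to $\lambda$. Then $\nu''_m=\int\nu'_{(m,s)}\,d\nu_m(s)$ is an invariant field over $M$ of measures equivalent to $\lambda$. By Remark~\ref{orient}, such a field exists for every $\alpha$. The maps $t\mapsto\nu_m''([0,t])$ belong to $\Homeo^{\rm Leb}(\T)$. They conjugate $\alpha$ to a cocycle that preserves $\lambda$, and so takes values in $\Isom(\T)$.

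Now suppose that $G$ does not have property $(T)$. By Theorem~\ref{Tfacts}(1), some orthogonal representation $V$ of $G$ has an unbounded $1$-cocycle $b$. The Gaussian construction \cite[App.~A.7]{BHV} gives a probability $G$-space $M$ and an equivariant isometric embedding of $V$ into $L^2(M)$, whose image consists of centered Gaussian variables. Then $c(g,m)=b(g^{-1})(m)$ is an $\R$-valued cocycle. Let $\alpha(g,m)$ be translation by $c(g,m)$, on $\R$ or on the projective line $\R\cup\{\infty\}\cong\T$.

Each of (2), (3) and (4) would give an invariant probability measure on $M\times_\alpha\R$ that projects to $\mu$. Then $c(g,\cdot)$ would be the difference of two random variables whose laws do not depend on $g$. So the laws of the variables $c(g,\cdot)$ would form a tight family. This is impossible, because they are Gaussian with unbounded variance.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{lattice}]
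An action of $\Gamma$ on $\T$ or $\R$ induces a cocycle over $G/\Gamma$ \cite[Prop.~4.2.13]{Zim}. An invariant field, evaluated at the trivial coset, is a $\Gamma$-invariant probability measure. So, by Theorem~\ref{main}, every such action preserves a probability measure.

An orientation-preserving action on $\R$ therefore fixes a point, namely the smallest median. If the action were nontrivial, we could apply this to a component of the complement of the fixed set, and obtain a contradiction.

For an action on $\T$, we may pass to a subgroup of finite index, which is again a lattice, and assume that orientation is preserved. Since there is an invariant probability measure, the rotation number is a homomorphism, and its kernel fixes the support of the measure pointwise. The kernel has finite index, because $\Gamma$ has property $(T)$. It acts trivially, by the preceding paragraph.

Finally, a countable left-orderable group embeds in $\Homeo_+(\R)$.
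\end{proof}

\section{A Kazhdan group that acts on the circle}\label{discrete}

We construct a group $\Lambda$, supported in an arc, that contains a small copy of a group in which $\Lambda$ itself has relative property $(T)$. We then add Thompson's group, and pass from relative property $(T)$ to property $(T)$ by the minimization method of Y.~Shalom \cite{Sha06} and M.~Mimura \cite{Mim}.

\begin{notation}
\leavevmode
\begin{itemize}
\item Unless stated otherwise, \emph{arcs} are proper closed arcs with dyadic endpoints.
\item $\Th$ is Thompson's group of dyadic piecewise linear homeomorphisms of $\T=\R/\Z$, and $\Fh_J$ is its subgroup of elements supported in the arc $J$. Both are finitely generated. The group $\Th$ is transitive on positively ordered $k$-tuples of dyadic points, for each $k$. The elements of $\Fh_J$ that are trivial near the endpoints of $J$ form a perfect group. (See \cite{CFP}.)
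\item Fix arcs $J$ and $J^+$, with $J$ in the interior of $J^+$. Fix $h\in\Fh_{J^+}$ that moves every interior point of $J^+$ forward, such that $hJ\cap J=\emptyset$. The arcs $h^nJ$ ($n\ge0$) are disjoint, and converge to an endpoint of $J^+$.
\item If homeomorphisms supported in $J^+$ move pairwise disjoint sets of points, then their infinite product is an increasing bijection of $J^+$, and hence a homeomorphism. We use such products freely.
\item A subgroup of a group $\Gamma$ is \emph{$\Gamma$-bounded} if it has a fixed point in every affine action of $\Gamma$.
\end{itemize}
\end{notation}

\begin{lem}\label{glue}
Let $A$ be a finite set of homeomorphisms supported in $J$, and let $\Gamma$ be a group of homeomorphisms that contains $A$ and $h$. Assume that $\langle h\rangle$ is $\Gamma$-bounded, and that
\[ N_a=\langle h^nah^{-n}\mid n\ge0\rangle \]
is $\Gamma$-bounded for each $a\in A$. Then $\langle A\rangle$ is $\Gamma$-bounded.
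\end{lem}

\begin{proof}
Fix an affine action of $\Gamma$, and a point $x$ that is fixed by $h$. For $E\subset\mathbb N=\{0,1,2,\dots\}$, let $F_a^E$ be the fixed set of $\{h^nah^{-n}\mid n\in E\}$. This is a nonempty closed affine subspace. Since $h$ fixes $x$, the distance $d(x,F_a^{[k,k+l]})$ does not depend on $k$. It tends to $d(x,F_a^{\mathbb N})$ as $l\to\infty$. Hence, if $E$ contains arbitrarily long intervals, then $d(x,F_a^E)=d(x,F_a^{\mathbb N})$. Since $F_a^{\mathbb N}\subset F_a^E$, the point of $F_a^E$ nearest to $x$ then lies in $F_a^{\mathbb N}$.

Choose disjoint sets $E_a$ of positive integers, for $a\in A$, each containing arbitrarily long intervals. Let $\pi_a$ be the orthogonal projection onto $F_a^{E_a}$. We have just seen that $a$ fixes $\pi_ax$.

The projection $\pi_a$ commutes with every element of $\Gamma$ that is supported outside $\bigcup_{n\in E_a}h^nJ$. In particular, it commutes with every element of $A$, and it preserves $F_b^{E_b}$ for $b\ne a$. The latter implies that the projections $\pi_a$ commute with each other. So the point $(\prod_a\pi_a)x$ is fixed by every $a\in A$.
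\end{proof}

Enlarge $\{h^nJ\}_{n\ge0}$ to a countable family $\{J_q\}_{q\in\mathcal Q}$ of disjoint closed arcs (not necessarily dyadic) in the interior of $J^+$. We require that their union be dense in $J^+$, and that $\mathcal Q$, in its natural order, be isomorphic to $\mathbb Q$. (Use the gaps of Cantor sets in the complementary intervals.) Write $h^nJ=J_{q_n}$. Choose increasing homeomorphisms $\phi_q\colon J\to J_q$, with $\phi_{q_n}=h^n|_J$. For $a$ supported in $J$, let $a_q$ be $\phi_qa\phi_q^{-1}$, extended by the identity.

\begin{lem}\label{relT}
There are integers $(k_q)_{q\in\mathcal Q}$, and a finite set $\Sigma$ of homeomorphisms supported in $J^+$, with the following property. Let $a$ be any homeomorphism supported in $J$, and put
\[ a^\sharp=\prod_{q\in\mathcal Q}a_q^{k_q}. \]
If a group $\Gamma$ of homeomorphisms contains $\Sigma$ and $a^\sharp$, then it contains $N_a$, and $N_a$ is $\Gamma$-bounded.
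\end{lem}

\begin{proof}
Let $\mathcal A$ and $\Phi$ be as in Theorem~\ref{Tfacts}(3). Choose a $\Z$-basis $e_0,e_1,\dots$ of $\mathcal A$ with $e_0=(1,0,0)$, and note that the $\Phi$-orbit of $e_0$ generates $\mathcal A$. Let $\mathcal X$ be the smallest $\Phi$-invariant subgroup of $\Hom(\mathcal A,\Z)$ that contains the coordinate functionals $e_n^*$. It is countable.

A \emph{labeling} is a map $\chi\colon\mathcal Q\to\mathcal X$, such that the preimage of every point is dense in $\mathcal Q$. A labeling defines a homomorphism
\[ a^\chi\colon\mathcal A\to\Homeo_+(\T),\qquad a^\chi(v)=\prod_qa_q^{\chi_q(v)} . \]
For any two labelings $\chi$ and $\chi'$, a back-and-forth argument gives an order automorphism $\beta$ of $\mathcal Q$ with $\chi'_{\beta q}=\chi_q$. The maps $\phi_{\beta q}\phi_q^{-1}$ form an increasing bijection of a dense subset of $J^+$. So they extend to a homeomorphism $[\chi,\chi']$ supported in $J^+$. This homeomorphism does not depend on $a$, and it conjugates $a^\chi(v)$ to $a^{\chi'}(v)$ for every $v$.

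Fix a labeling $\chi$, and put $k_q=\chi_q(e_0)$, so that $a^\sharp=a^\chi(e_0)$. For each free generator $s$ of $\Phi$, the map $\chi^s\colon q\mapsto\chi_q\circ s$ is a labeling. Define $\chi'_{q_n}=\chi_{q_n}+e_n^*$, and $\chi'_q=\chi_q$ for all other $q$. This is also a labeling, because a bounded interval of $\mathcal Q$ contains only finitely many of the $q_n$. Let $\Sigma$ consist of $[\chi,\chi']$ and the elements $[\chi,\chi^s]$.

Since $\Phi$ is free, the assignments $s\mapsto[\chi,\chi^s]$ and $v\mapsto a^\chi(v)$ define a homomorphism on $\Phi\ltimes\mathcal A$. Its image is generated by $a^\sharp$ and elements of $\Sigma$, so it lies in $\Gamma$. By Theorem~\ref{Tfacts}(3), $a^\chi(\mathcal A)$ is $\Gamma$-bounded, and so is its conjugate $a^{\chi'}(\mathcal A)$. Finally,
\[ a^{\chi'}(v)\,a^\chi(v)^{-1}=\prod_nh^na^{e_n^*(v)}h^{-n}. \]
So $N_a$ is contained in the product of these two subgroups, and has bounded orbits in every affine action of $\Gamma$.
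\end{proof}

Fix $\tau\in\Th$, such that $J'=\tau J^+$ lies in the interior of $J$. The next lemma encodes several homeomorphisms in a single one, by a classical commutator trick (cf.\ \cite{Gal,LRM}). The only twist is that the code must contain a copy of itself.

\begin{lem}\label{selfsim}
Let $A_0$ be a finite set of homeomorphisms supported in $J$. There is a homeomorphism $w$ supported in $J$, such that
\[ \tau a\tau^{-1},\ \tau a^\sharp\tau^{-1}\in\langle\Fh_J,w\rangle\qquad\text{for every }a\in A_0\cup\{w\}. \]
\end{lem}

\begin{proof}
Choose an arc $J''$ in the interior of $J$ that contains $J'$ in its interior. Choose $g\in\Fh_{J''}$, such that the arcs $g^nJ'$ are disjoint. Let $\ell=2|A_0|+2$, and choose $u_1,\dots,u_\ell\in\Fh_J$, such that the arcs $u_jJ''$ are disjoint. For homeomorphisms $b_1,\dots,b_\ell$ supported in $J'$, put
\[ \Xi=\Xi(b_1,\dots,b_\ell)=\prod_{j=1}^\ell\prod_{n\ge0}u_jg^nb_jg^{-n}u_j^{-1}. \]
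On $J''$, the map $\xi_j=u_j^{-1}\Xi u_j$ agrees with $\prod_{n\ge0}g^nb_jg^{-n}$. Therefore $\xi_jg\xi_j^{-1}g^{-1}=b_j$, and so $b_j\in\langle\Fh_J,\Xi\rangle$.

Let $b_1,\dots,b_{\ell-2}$ list the elements $\tau a\tau^{-1}$ and $\tau a^\sharp\tau^{-1}$, for $a\in A_0$. It suffices to solve the equation
\[ w=\Xi(b_1,\dots,b_{\ell-2},\tau w\tau^{-1},\tau w^\sharp\tau^{-1}). \]
This equation has the form
\[ w=w_0\prod_i\zeta_iw^{n_i}\zeta_i^{-1}, \]
where $w_0=\Xi(b_1,\dots,b_{\ell-2},e,e)$, the $n_i$ are integers, and the $\zeta_i$ are the embeddings $u_{\ell-1}g^n\tau$ and $u_\ell g^n\tau\phi_q$ of $J$ into itself. The arcs $\zeta_iJ$ are disjoint from each other and from the support of $w_0$. A solution is
\[ w=\prod_{r\ge0}\ \prod_{i_1,\dots,i_r}(\zeta_{i_1}\cdots\zeta_{i_r})\,w_0^{\,n_{i_1}\cdots n_{i_r}}\,(\zeta_{i_1}\cdots\zeta_{i_r})^{-1}. \]
Indeed, the factors move pairwise disjoint sets of points, so the product is defined and its powers can be computed factor by factor. Grouping the factors with $r\ge1$ according to $i_1$ gives the equation.
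\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
Let $A_0$ be a finite set of homeomorphisms supported in $J$ that contains generators of $\Fh_J$, and also $\tau h\tau^{-1}$ and $\tau\Sigma\tau^{-1}$. Any finitely generated left-orderable group acts faithfully on $J$, so we may include generators of such a group in $A_0$. Let $w$ be given by Lemma~\ref{selfsim}, and put
\[ A=A_0\cup\{w\},\qquad\Lambda=\langle A\rangle,\qquad\Gamma=\langle\Th,\Lambda\rangle . \]
Then $\Gamma$ is finitely generated, $\tau\Lambda\tau^{-1}\subset\Lambda$, and $\Gamma$ contains $\Sigma$ and $a^\sharp$ for every $a\in A$.

\step{1}{$\Lambda$ is $\Gamma$-bounded.}
By Lemma~\ref{relT}, $N_a$ is $\Gamma$-bounded for each $a\in A$. Since $h$ is conjugate in $\Gamma$ to an element of $A$, the group $\langle h\rangle$ is also $\Gamma$-bounded. So Lemma~\ref{glue} applies.

\medskip
For an arc $U$, let $\Lambda_U$ be the group generated by all conjugates $t\Lambda t^{-1}$, such that $t\in\Th$ and $tJ$ lies in the interior of $U$. If $t\in\Th$ and $tU\subset U$, then $t\Lambda_Ut^{-1}\subset\Lambda_U$.

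\step{2}{$\Lambda_U$ is $\Gamma$-bounded.}
After conjugating by an element of $\Th$, we may assume that $U=J$. If $tJ$ lies in the interior of $J$, then $t$ agrees on $J$ with $f\tau$, for some $f\in\Fh_J$. So $t\Lambda t^{-1}=f\tau\Lambda\tau^{-1}f^{-1}\subset\Lambda$. Thus $\Lambda_J\subset\Lambda$.

\medskip
Now let $U=[0,\frac34]$ and $V=[\frac12,\frac54]$. Their interiors cover $\T$, and they have four distinct endpoints.

\step{3}{$\Lambda_U$ and $\Lambda_V$ generate $\Gamma$.}
Let $\Th_0$ be the group generated by the elements of $\Th$ that are supported in the interior of $U$ or in the interior of $V$. It lies in $\langle\Lambda_U,\Lambda_V\rangle$, and it is transitive on the dyadic points. Given $t\in\Th$, we can multiply by an element of $\Th_0$ to make $t$ fix $\frac14$, and then by another to make it trivial near $\frac14$. After this, an element supported in the interior of $U$ conjugates $t$ to an element supported in the interior of $V$. So $\Th_0=\Th$. Since $\Lambda$ is conjugate under $\Th$ to a subgroup of $\Lambda_U$, the assertion follows.

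\step{4}{$\Th$ is generated by the elements $t$ with $tU\subset U$ and $tV\subset V$.}
Let $\Th_1$ be the group that they generate. If $t\in\Th$ fixes three of the four endpoints, then either $t$ or $t^{-1}$ is such an element. So $\Th_1$ contains the stabilizer of the $4$-tuple of endpoints. Moreover, the $\Th_1$-orbit of this tuple is closed under moving one point at a time, between its two neighbors. Any two positively ordered dyadic $4$-tuples are connected by such moves. Hence $\Th_1=\Th$.

\step{5}{$\Gamma$ has property $(T)$.}
Suppose not. Choose a finite generating set $S\subset\Lambda_U\cup\Lambda_V$. Consider all triples that consist of
\begin{itemize}
\item an affine action of $\Gamma$ with $\max_{s\in S}\|sz-z\|\ge1$ for all $z$;
\item a point $x$ fixed by $\Lambda_U$; and
\item a point $y$ fixed by $\Lambda_V$.
\end{itemize}
Such triples exist, by Theorem~\ref{Tfacts}(2) and Step~2. Each $s\in S$ moves $x$ by at most $2\|x-y\|$. So we can take the ultralimit, based at $x$, of a sequence of triples along which $\|x-y\|$ tends to its infimum. The displacement condition passes to the ultralimit. Thus there is a triple for which $\|x-y\|$ is minimal, and we fix one.

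Let $\mathcal V$ be the space of vectors fixed by the linear part of the action. Suppose that $(x',y')$ is another minimizing pair for the same action. By considering midpoints and using strict convexity, we see that $x'-y'=x-y$. Then $x'-x=y'-y$ is fixed by the linear parts of both $\Lambda_U$ and $\Lambda_V$, so it lies in $\mathcal V$.

If $t$ is as in Step~4, then $(t^{-1}x,t^{-1}y)$ is such a pair, because $t\Lambda_Ut^{-1}\subset\Lambda_U$ and $t\Lambda_Vt^{-1}\subset\Lambda_V$. So $t$ preserves the affine subspace $x+\mathcal V$. By Step~4, all of $\Th$ preserves it. The group $\Lambda_U$ fixes this subspace pointwise, and hence so does every $\Th$-conjugate of $\Lambda$. By Step~3, these conjugates generate $\Gamma$. So $\Gamma$ fixes $x$, which contradicts the displacement condition.

\step{6}{The group $\widetilde\Gamma$ of lifts has property $(T)$.}
This group is a central extension of $\Gamma$ by the integer translations. Consider the periodic lifts of the generators of $\Th_0$ that have fixed points. They lie in two perfect groups, one for $U$ and one for $V$, so they generate a perfect subgroup of $\widetilde\Gamma$. By Step~3, this subgroup surjects onto $\Th$. So it contains a lift of the rotation by $\frac12$, whose square is a nonzero integer translation. Since $\Gamma$ has finite abelianization, it follows that $\widetilde\Gamma$ does too. Now Theorem~\ref{Tfacts}(4) applies. Finally, $\widetilde\Gamma$ is left-orderable, because it is a subgroup of $\Homeo_+(\R)$.
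\end{proof}

\end{document}
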